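# The hydrodynamic limit of action-minimizing particles with strong interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the hydrodynamic limit, in every dimension, for action-minimizing particles whose pair interaction has strength of order one and range comparable to the distance between neighbours. The limit is governed by a convex effective Lagrangian of density and current, given by a many-body cell problem. This settles, on the torus, the strongly interacting case left open by Feng. For Newtonian particles we show that minimizers converge to solutions of the compressible Euler equations, with a (negative) pressure determined by the ground-state energy, and that no heat is produced. When each particle has a prescribed destination, we also obtain smooth rotational flows and, at low Mach number, smooth incompressible Euler flows. No ergodicity, local equilibrium or crystallization is assumed.

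## 1. Introduction

### 1.1 The problem and previous results

Consider $N\sim n^d$ particles in a box of side $n$, observed for a time of order $n$, with Lagrangian

$$\sum_i L(q_i,\dot q_i)+\sum_{i<l}W(q_i-q_l).\tag{1}$$

Feng [Fe] proposed to obtain the hydrodynamics of action minimizers from the convergence of minimal actions, that is, of solutions of Hamilton–Jacobi equations. He did this for periodic $L$, with $W$ replaced by a weak mean-field interaction $N^{-1}V(\cdot/n)$. The averaging then involves one particle at a time, and the interaction produces no local pressure. In Section 1.3 of [Fe] he poses the strongly interacting problem, and expects both pressure and heat to appear.

The strongest related results we know are the following.

- Ding, Ekren, Han and Zitridis [DEHZ] obtained homogenization rates in Wasserstein space, using a one-particle cell problem. Park [Pa] treated nonconvex mean-field Hamiltonians, for data depending only on the mean position. Gladbach and Kepka [GK] identified limits of mean-field actions. None of these covers (1).
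- For short-range interactions, the static continuum limit is known [Ru, HSV]. In dimension one, where particles are ordered, there are particle approximations of local mean field games [DDGR] and a hydrodynamic limit for gradient flows [MS].
- Cell formulas in density and current are known for transport on periodic graphs [GKMP]. There the microscopic problem is already convex, whereas (1) is not.
- For the initial value problem, Euler equations have been derived with added noise [OVY], for interaction range much larger than the particle spacing [Oe], for Coulomb forces [HI], and for dilute gases [DHM]. See [PS] for a survey.

### 1.2 Setting

The function $L$ is continuous, $\mathbb Z^d$-periodic in $q$ and convex in $v$, with $c|v|^2-C\le L(q,v)\le C(1+|v|^2)$. These are Feng's assumptions.

The potential $W$ is even and continuous away from $0$. For some $\kappa>d$ it satisfies $|W(q)|\le C|q|^{-\kappa}$ when $|q|\ge1$. It is of one of two types.

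- **Soft:** $W\ge0$ is continuous on $\mathbb R^d$ and $W(0)>0$. Put $s=0$ and $\gamma=2$.
- **Singular:** $c|q|^{-s}\le W(q)\le C|q|^{-s}$ near $0$, with $s>d$. Put $\gamma=1+s/d$.

The singular class contains the hypersingular Riesz potentials and potentials of Lennard-Jones type. Define $w(r)=r^{-s}$ for $r\le1$ and $w(r)=r^{-\kappa}$ for $r\ge1$.

Let $\mathbb T=\mathbb R^d/\mathbb Z^d$, and let $n\to\infty$ through the integers with $N/n^d\to m>0$. For $x\in\mathbb T^N$ set

$$\mu_x=\frac1{n^d}\sum_i\delta_{x_i},\qquad U_n(x)=\frac1{2n^d}\sum_i\sum_{(l,z)\ne(i,0)}W\big(n(x_i-x_l-z)\big),$$

where $z$ ranges over $\mathbb Z^d$. A *motion* is a path $X\in H^1([0,T];\mathbb T^N)$. Its action is

$$A_n(X)=\int_0^TL_n(X,\dot X)\,dt,\qquad L_n(x,v)=\frac1{n^d}\sum_iL(nx_i,v_i)+U_n(x).$$

This is (1) in macroscopic units. Configurations $x^n$ are *admissible data for* $\rho_0$ if $\mu_{x^n}\to\rho_0$ weakly and $\sup_nU_n(x^n)<\infty$. They need not be close to ground states.

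A *flow* is a pair $(\rho,j)\in L^1((0,T)\times\mathbb T)$ with $\rho\ge0$ of mass $m$, $\partial_t\rho+\operatorname{div}j=0$, and $\iint(|j|^2/\rho+\rho^\gamma)<\infty$. We take $t\mapsto\rho_t$ weakly continuous and write $j=\rho u$. We say $X^n\to(\rho,j)$ if, against smooth functions on $[0,T]\times\mathbb T$,

$$\mu_{X^n(t)}\,dt\to\rho,\qquad n^{-d}\sum_i\dot X^n_i\,\delta_{X^n_i(t)}\,dt\to j .$$

### 1.3 The cell problem and the limit theorem

A **convoy** consists of a closed axis-parallel cube $Q\subset\mathbb R^d$ of side $R$, a period $S>0$, a vector $z\in\mathbb Z^d$, and $k\ge0$ paths $q_i\in H^1([0,S];\mathbb R^d)$ such that

$$q_i(t)\in Q+tz/S,\qquad q(S)\text{ is a permutation of }q(0)+z.$$

Its density is $k/R^d$, its velocity is $z/S$, and its current is their product. Its *cost* is the time integral of (1), divided by $R^dS$. Define

$$\mathcal L(\rho,j)=\inf\ \liminf_{\nu\to\infty}\ \operatorname{cost}(\mathcal C_\nu).\tag{2}$$

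The infimum is over sequences of convoys with $R_\nu\to\infty$ whose density and current tend to $(\rho,j)$. Put $\mathcal A(\rho,j)=\iint\mathcal L(\rho,j)\,dx\,dt$.

**Theorem 1 (hydrodynamic limit).** Let $d\ge1$.

**(a)** $\mathcal L$ is convex and lower semicontinuous, and
$$c\big(|j|^2/\rho+\rho^\gamma\big)-C\rho\le\mathcal L(\rho,j)\le C\big(|j|^2/\rho+\rho^\gamma+\rho\big).$$

**(b)** Motions of bounded action have a subsequence converging to a flow. If $X^n\to(\rho,j)$, then $\liminf A_n(X^n)\ge\mathcal A(\rho,j)$.

**(c)** Every flow is the limit of motions with $A_n(X^n)\to\mathcal A(\rho,j)$. Either or both endpoints may be prescribed, up to permutation, to be any admissible data for $\rho_0$ and $\rho_T$.

**(d)** Let $x^n,y^n$ be admissible data, let $F,G$ be weakly continuous functions of a finite positive measure, and let $\alpha>0$. The following infima, taken over motions with $X(0)=x^n$, converge:

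$$\inf\{A_n(X):\mu_{X(T)}=\mu_{y^n}\},\tag{3}$$
$$\inf\Big\{A_n(X)+\int_0^TF(\mu_{X(t)})\,dt+G(\mu_{X(T)})\Big\},\tag{4}$$
$$\inf\int_0^\infty e^{-t/\alpha}\big(L_n(X,\dot X)+F(\mu_{X(t)})\big)\,dt.\tag{5}$$

Their limits are the minima of the same problems for flows, with $L_n$ replaced by $\int\mathcal L(\rho,j)\,dx$. Minimizers converge, along subsequences, to minimizers.

Up to sign, (4) and (5) are the Hamilton–Jacobi semigroup and resolvent of [Fe]. Mean-field terms can be included in $F$. The one-particle effective Hamiltonian $\rho\bar H(P)$ is now replaced by $\sup_j\{P\cdot j-\mathcal L(\rho,j)\}$.

### 1.4 Pressure and heat

Let $e(\rho)$ be the ground-state energy per unit volume. Precisely, it is the least value of $\liminf R^{-d}\sum_{i<l}W(q_i-q_l)$ over sequences of $k$-point configurations in cubes of side $R\to\infty$, with $k/R^d\to\rho$.

The next two theorems assume:

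**(N)** $L=\frac12|v|^2$. The potential is $C^2$ (away from $0$ if singular), and $|q||\nabla W|+|q|^2|\nabla^2W|\le Cw(|q|)$. If $W$ is singular then $s\ge2$, which is automatic for $d\ge2$.

The microscopic equations are then Newton's equations for the pair potential $-W$:

$$\ddot q_i=\sum_{l\ne i}\nabla W(q_i-q_l).\tag{6}$$

**Theorem 2 (from Newton to Euler).** Assume (N). Then $e$ is convex, $e\in C^1(0,\infty)$, and $\mathcal L=|j|^2/2\rho+e(\rho)$. Put $p(\rho)=e(\rho)-\rho e'(\rho)$ and $p(0)=0$.

Minimizers $X^n$ of (3), or of (4) with $F=0$, exist and solve (6) in microscopic units. Along any subsequence with $X^n\to(\rho,\rho u)$, the following hold.

**(a)** The force density $n^{-d}\sum_i\ddot X_i^n\delta_{X^n_i}\,dt$ converges to $-\nabla p(\rho)$ in distributions, and
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p(\rho)=0.\tag{7}$$

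**(b)** The temperature is zero: for every continuous vector field $b$,
$$\int_0^T n^{-d}\sum_i|\dot X^n_i-b(t,X^n_i)|^2dt\to\iint\rho|u-b|^2 .$$

**(c)** No energy is lost. The conserved microscopic energy $\frac12n^{-d}\sum|\dot X^n_i|^2-U_n(X^n)$ converges, and its limit equals $\int(\frac12\rho|u|^2-e(\rho))\,dx$ for almost every $t$.

If $e$ is strictly convex, the whole sequence of minimizers of (3) converges.

So the pressure Feng expected does appear, but for indistinguishable Newtonian particles the heat does not.

For $W=|q|^{-s}$, scaling gives $e=e(1)\rho^{1+s/d}$ with $e(1)>0$, and $p=-(s/d)e$. For $d=1$ and $s=2$, (7) is Matytsin's equation [Ma].

Now give each particle its own destination. Let $A_n^\Lambda$ be the action with $W$ replaced by $\Lambda W$. Its minimizers solve the same equations (6) on the time scale $n\sqrt\Lambda$, so large $\Lambda$ is the low Mach number regime.

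**Theorem 3 (rotational and incompressible flows).** Assume (N) and $d\ge2$. Let $\bar\rho>0$, $\bar u$ and $\psi$ be smooth on $[0,T]\times\mathbb T$, with
$$\partial_t\bar\rho+\operatorname{div}(\bar\rho\bar u)=0,\qquad\partial_t\bar u+\bar u\cdot\nabla\bar u+\nabla\psi=0.$$
Suppose $\nabla^2\psi\le b_0I$ with $0\le b_0T^2<\pi^2$.

Let $x^n$ be $(c/n)$-separated, with $\mu_{x^n}\to\bar\rho_0$. Let $Y_i$ be the trajectory of $\bar u$ from $x^n_i$, lifted to $\mathbb R^d$. Let $X^n$ minimize $A^\Lambda_n$ among lifted paths that agree with $Y$ at $t=0$ and $t=T$. Put
$$D(\Lambda)=\limsup_{n\to\infty}\int_0^Tn^{-d}\sum_i|\dot X^n_i-\dot Y_i|^2dt.$$

**(a)** If $\psi=-e'(\bar\rho)$, so that $(\bar\rho,\bar u)$ solves (7), then $D(1)=0$.

**(b)** Suppose $\bar\rho\equiv m$, so that $\bar u$ solves the incompressible Euler equations with pressure $\psi$. If $e$ is not affine on any interval containing $m$, then $D(\Lambda)\to0$ as $\Lambda\to\infty$. For $W=|q|^{-s}$ we have $D(\Lambda)\le C/\Lambda$.

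**Scope.** The sign of $W$ is forced by minimization. If $W$ is continuous with $W(0)<0$, collapsing the particles sends the action to $-\infty$. With our sign $p$ is nonincreasing, so (7) is not the hyperbolic system of an ordinary gas. The equation in Theorem 3(b) is the usual physical one. We make no claim about non-minimizing trajectories. We identify the limits of (4) and (5) by variational formulas, and do not prove a comparison principle for the limiting equation.

**Method.** Rearranging all particles over a macroscopic distance $h$ costs only $O(h)$ of action, even for singular $W$. For the lower bound, we cut any motion into pieces and close each piece up into a convoy. For the upper bound, we tile a flow with convoys and rearrange between time steps. Convexity of $\mathcal L$ then follows by comparing the two bounds.

## 2. Energy and rearrangement

For $k$ points in $\mathbb R^d$ write $U(q)=\sum_{i<l}W(q_i-q_l)$ and $E(q)=\sum_{i<l}w(|q_i-q_l|)$. Define $E_n$ as $U_n$, with $w(|\cdot|)$ in place of $W$. The first lemma is a form of superstability [Ru].

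**Lemma 4.**

(i) If the points lie in a cube of side $R\ge1$, then $k+E\ge cR^d(k/R^d)^\gamma$.

(ii) We have $cE-Ck\le U\le CE$. Likewise $cE_n-CN/n^d\le U_n\le CE_n$.

*Proof.* (i) We may assume $k>2^{d+1}R^d$, since otherwise the term $k$ suffices.

In the singular case, divide the cube into $M^d$ equal subcubes, with $M=\lfloor(k/2)^{1/d}\rfloor$. At least $k-M^d\ge k/2$ pairs share a subcube. Hence $E\ge ck(M/R)^s\ge ck(k/R^d)^{s/d}$.

In the soft case, use $\lceil R\rceil^d$ subcubes. Each pair sharing a subcube contributes at least $c$, so Cauchy–Schwarz gives $k+E\ge ck^2/R^d$.

(ii) The upper bound holds because $|W|\le Cw$. Let $\nu_\Delta$ be the number of points in the unit lattice cube $\Delta$. Young's inequality and (i) give
$$\sum_{i,l}(1+|q_i-q_l|)^{-\kappa}\le C\sum_\Delta\nu_\Delta^2,\qquad\sum_\Delta\nu_\Delta^\gamma\le C(k+E).\tag{8}$$

In the singular case, $W\ge cw-C(1+|q|)^{-\kappa}$ and $\gamma>2$. Apply (8) and $\nu^2\le\delta\nu^\gamma+C_\delta\nu$ with $\delta$ small.

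In the soft case, $E\le C\sum\nu_\Delta^2$. Subdividing into small cubes within which $W\ge W(0)/2$ gives $\sum\nu_\Delta^2\le C(k+U)$.

The same proof works on the torus. ∎

Adding a constant to $L$ adds a multiple of $\rho$ to $\mathcal L$ and does not affect Theorem 1. In Sections 2–4 we therefore assume that $L\ge0$ and
$$\sum_iL(q_i,v_i)+U(q)\ \asymp\ k+\sum_i|v_i|^2+E(q),\tag{9}$$
and likewise on the torus. Here $\asymp$ means two-sided bounds up to constants. All actions are now nonnegative.

Three properties of $\mathcal L$ follow directly. It is lower semicontinuous, by a diagonal argument. Enlarging the cube of a convoy gives
$$\mathcal L(\theta\rho,\theta j)\le\theta\mathcal L(\rho,j),\qquad0<\theta\le1.\tag{10}$$
Finally,
$$\mathcal L(\rho,j)\asymp\rho+|j|^2/\rho+\rho^\gamma.\tag{11}$$
For the lower bound in (11), use (9), Lemma 4(i), and Cauchy–Schwarz with $\sum_i\int_0^S\dot q_i\,dt=kz$. For the upper bound, rigidly translate a cubic lattice of spacing $\rho^{-1/d}$. Its energy satisfies $E\le Ck(1+\rho^{\gamma-1})$.

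Let $\mathsf d$ be the quadratic Wasserstein distance between measures of equal mass. For empirical measures it is attained by a permutation.

**Lemma 5 (rearrangement).** For $x,y\in\mathbb T^N$ and $\sigma>0$, there is a motion of duration $\sigma$ from $x$ to a permutation of $y$ with action at most
$$C\Big[\frac{\mathsf d^2(\mu_x,\mu_y)}\sigma+\sigma\Big(\frac N{n^d}+E_n(x)+E_n(y)\Big)\Big].$$
The same holds for finite configurations in $\mathbb R^d$, without periodic images. In that case the motion stays in the convex hull of the two configurations.

*Proof.* Choose an optimal matching, with lifts realizing the distances, and move along straight lines at constant speed. The kinetic term in (9) integrates to $\mathsf d^2/\sigma$.

Let $a$ and $a'$ be the initial and final differences of two particles, or of a particle and a periodic image. Exchanging their destinations cannot lower the matching cost, so $a\cdot a'\ge0$. Therefore, for $0\le\theta\le1$,
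$$|(1-\theta)a+\theta a'|\ge\tfrac12\min(|a|,|a'|).$$
The function $w$ is nonincreasing and $w(r/2)\le Cw(r)$. Hence $E_n\le C(E_n(x)+E_n(y))$ throughout the motion. Now apply (9). ∎

The fact that optimal matchings avoid collisions is known in robotics [TMK].

## 3. Compactness and the lower bound

We prove Theorem 1(b). Passing to a subsequence, assume $A_n(X^n)\to A_*<\infty$.

**Compactness.** By (9), the measures $\eta^n=n^{-d}\sum_i\delta_{X^n_i}$ on $C([0,T];\mathbb T)$ have bounded kinetic action, so they are tight. Let $\eta^n\to\eta$ along a subsequence.

In a Skorokhod representation the paths converge uniformly and their derivatives converge weakly in $L^2$. Hence $\eta$ has finite kinetic action, and $X^n\to(\rho,j)$. Here $\rho$ and $j$ are the images of $dt\,d\eta$ and $\dot\omega\,dt\,d\eta$ under $(t,\omega)\mapsto(t,\omega(t))$. Also $\mu_{X^n(t)}\to\rho_t$ weakly, uniformly in $t$.

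Let $\nu^n(t,x)$ be the number of particles in the cube of the $1/n$-grid containing $x$. By (8), $\nu^n$ is bounded in $L^\gamma$. It converges weakly to $\rho$, so $\rho\in L^\gamma$.

The image of $|\dot\omega|^2dt\,d\eta$ therefore has a density $\mathsf k\in L^1$. Jensen's inequality gives $|j|^2/\rho\le\mathsf k$. So $(\rho,j)$ is a flow.

**Step 1: cells.** Fix $\beta\in(0,1)$ and a continuous field $b$ with $\iint\rho|u-b|^2\le\beta^2$. Divide $\mathbb T$ into cubes $Q$ of side $h$ and centre $c_Q$. Take a time step $\tau$ dividing $T$.

We let $n\to\infty$, then $\tau\to0$, then $h\to0$, and finally $\beta\to0$. Constants $C$ do not depend on these parameters.

By averaging, choose an offset $t_n\in[0,\tau)$ such that
$$\tau\sum_{0\le l<T/\tau}E_n(X^n(t_n+l\tau))\le C.\tag{12}$$
Pass to a subsequence along which $t_n$ converges. Consecutive times in (12) bound intervals $J^n$, which converge to intervals $J=[t_J,t_J+\tau]$. For a cell $B=J\times Q$, put $v_B=b(t_J,c_Q)$.

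Let $Q^-\subset Q$ be the concentric closed cube at distance $\delta\in[\sqrt\tau,2\sqrt\tau]$ from $\partial Q$. A particle is *kept in $B$* if it stays in $Q^-$ throughout $J^n$. For all but countably many $\delta$, the path measure of the kept particles converges, for every $B$, to
$$\eta_B=\eta|_{\{\omega(J)\subset Q^-\}}.$$
Fix such a $\delta$. Let $(\rho',j')$ be the density and current of $\eta_B$ on each $B$, and zero outside the cells.

For $dt\,d\eta$-almost every $(t,\omega)$, the point $\omega(t)$ is interior to a cube. So $\omega$ is kept at time $t$ once $\tau$ is small. Hence
$$(\rho',j')\to(\rho,j)\ \text{ in }L^1\text{ as }\tau\to0,\qquad\rho'\le\rho,\qquad|j'|^2/\rho'\le\mathsf k.\tag{13}$$

**Step 2: discarding the other particles.** Let $a^n_B$ be the action during $J^n$ of the particles kept in $B$. Here they are regarded as an isolated system in $\mathbb R^d$, with the same normalization as $A_n$. We claim that, for some $\theta>0$,
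$$\limsup_n\sum_Ba^n_B\le A_*+C\|\rho-\rho'\|_1^\theta.\tag{14}$$

In the soft case every omitted term is nonnegative. In the singular case the omitted $L$-terms are nonnegative, and $W\ge-C(1+|q|)^{-\kappa}$. Two kinds of pairs are omitted.

First, kept particles in different cubes of the lifted grid are at distance at least $2\delta$. Together these pairs contribute $O(n^{d-\kappa})$ for fixed $\delta$.

Second, there are pairs containing a discarded particle. Let $\tilde\nu^n\le\nu^n$ count the discarded particles. By Young's inequality, these pairs contribute at least $-C\|\tilde\nu^n\|_2\|\nu^n\|_2$. Since $1<2<\gamma$, interpolation bounds this below by $-C\|\tilde\nu^n\|_1^\theta$. Finally $\|\tilde\nu^n\|_1\to\|\rho-\rho'\|_1$, which proves (14).

**Step 3: closing a cell into a convoy.** Choose $z_n\in\mathbb Z^d$ with $z_n/n\to\tau v_B$. Follow the kept particles during $J^n$. Then use Lemma 5, for a time $\beta\tau$, to bring them to their initial configuration translated by $z_n/n$.

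For small $\tau$ we have $|z_n/n|<\delta$. The whole motion then lies in $Q+\theta' z_n/n$ for every $\theta'\in[0,1]$. In microscopic units it is therefore a convoy of side $nh$ and period $n\tau(1+\beta)$.

Its density and current tend to
$$\zeta_B=\Big(r_B,\frac{r_Bv_B}{1+\beta}\Big),$$
where $r_B$ is the mean of $\rho'$ over $B$. Let $c^n_B$ be the action of the closing motion. Definition (2) gives
$$|B|\,\mathcal L(\zeta_B)\le\liminf_n\,(a^n_B+c^n_B).\tag{15}$$

**Step 4: the cost of closing.** The distance appearing in Lemma 5 converges to a number $\mathsf d_B$. It is the distance between the initial and final densities of $\eta_B$, seen in the frame moving with velocity $v_B$.

In that frame the current is $j'-\rho'v_B$. The Benamou–Brenier inequality [AGS, Theorem 8.3.1] gives
$$\mathsf d_B^2\le\tau\iint_B\frac{|j'-\rho'v_B|^2}{\rho'}.$$
Only the mean current enters this bound. The individual particles may have very different velocities.

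By Lemma 5 and (12),
$$\limsup_n\sum_Bc^n_B\le C\beta+\frac C\beta\sum_B\iint_B\frac{|j'-\rho'v_B|^2}{\rho'}.$$
The integrand is at most $2\mathsf k+2\|b\|_\infty^2\rho$. By (13) and dominated convergence, the sum tends to $\iint\rho|u-b|^2\le\beta^2$ as $\tau\to0$ and then $h\to0$.

**Conclusion.** Let $\zeta^\beta$ equal $\zeta_B$ on each cell and zero elsewhere. By (13)–(15) and Step 4, we can choose $h$ and $\tau$ so that
$$\|\zeta^\beta-(\rho,j)\|_1\le C\beta,\qquad\iint\mathcal L(\zeta^\beta)\le A_*+C\beta.$$
Let $\beta\to0$ along a sequence for which $\zeta^\beta$ converges almost everywhere. Lower semicontinuity of $\mathcal L$ and Fatou's lemma give $\mathcal A(\rho,j)\le A_*$. ∎

## 4. The upper bound and convexity

Let $\mathcal A^+(\rho,j)$ be the infimum of $\limsup A_n(X^n)$ over sequences $X^n\to(\rho,j)$. On motions of bounded action, our convergence is given by a metric built from countably many test functions. Diagonal arguments show that the infimum is attained and that $\mathcal A^+$ is lower semicontinuous.

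**Proposition 6.** Let $(\rho,j)$ be a flow that is smooth on $[0,T]\times\mathbb T$, with $\rho>0$. Let $\lambda>1$, and let $g\ge\lambda^{-1}\mathcal L(\lambda\rho,\lambda j)$ be continuous. Then $\mathcal A^+(\rho,j)\le\iint g$.

*Proof.* Fix $M\ge10$. Divide space into cubes $Q$ of side $h$. Divide time into intervals $J=[t_J,t_J+\tau]$ with $Mh\le\tau\le2Mh$. A subscript $B=J\times Q$ on $\rho$, $u$ or $g$ means evaluation at $(t_J,c_Q)$.

We let $n\to\infty$, then $h\to0$, then $M\to\infty$. Constants may depend on $\rho,j,g,\lambda$, but not on $n,h,M$.

**Step 1: tiling.** For each $B$, use (2) to choose a convoy such that:

- its side $R$ is at least $1/h$;
- its density $k/R^d$ is within $h$ of $\lambda\rho_B$;
- its velocity $v_B$ is within $h$ of $u_B$;
- its cost is at most $\lambda g_B+h$.

Extend it to all times by repetition, translating by $z$ after each period.

Choose integers $N_B$ such that $N_B/n^d\to\int_Q\rho_{t_J}$, and such that they sum to $N$ for each $J$. Put $\lambda_1=\lambda^{1/(3d)}$, and let $Q^-$ now be the concentric cube of side $h/\lambda_1$.

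Consider the translates of the convoy by vectors of $\lceil\lambda_1R\rceil\mathbb Z^d$ whose cubes initially lie in $nQ^-$. They all have the same cost, since $L$ is periodic. For large $n$ they contain
$$\lambda^{1/3}(1+O(h))\,n^d\int_Q\rho_{t_J}>N_B$$
particles in total. Select $\lceil N_B/k\rceil$ of these copies, and delete the surplus particles from one of them. Run this block of $N_B$ particles during $J$.

This defines an $N$-particle motion $X$ on each $J$, with jumps between consecutive intervals.

**Step 2: the action.** By (9), the incomplete copy has negligible action. The internal actions of the copies in $B$ sum, in the limit, to
$$\tau\,\frac{\text{cost}}{\text{density}}\int_Q\rho_{t_J}\le|B|(g_B+Ch).$$

Two copies in the same block with offset $\lceil\lambda_1R\rceil y$ stay at distance at least $cR|y|$. So their interactions cost at most
$$Ck\sum_{y\ne0}(R|y|)^{-\kappa}\le Ch^{\kappa-d}$$
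per particle.

The block of $B$ stays in $Q^-+(t-t_J)v_B$. Suppose two cubes of the lifted grid have centres at sup-distance $r\ge h$. Their velocities differ by at most $Cr$. For small $h$, their blocks therefore stay at distance at least
$$r-h/\lambda_1-CMhr\ge cr.$$
For fixed $h$, the interactions between blocks are thus $O(n^{d-\kappa})$.

The total action is therefore at most $\iint g+o(1)$. The same computation on a fixed subinterval $I\subset J$ gives
$$\limsup_n\int_IE_n(X)\,dt\le C|I|.\tag{16}$$

**Step 3: density and current.** At time $t_J$, couple each block with $\rho_{t_J}|_Q$. On $Q$, the flow of $u$ during $J$ differs from translation with velocity $v_B$ by $O(\tau^2)=O(M^2h^2)$. After normalizing masses, we get
$$\limsup_n\ \sup_t\ \mathsf d(\mu_{X(t)},\rho_t)\le Ch.\tag{17}$$

Over one period, each complete copy satisfies $\sum_i\int\dot q_i=kSv_B$. A smooth test function varies by $O(1/n)$ over that copy during that period. So replacing each $\dot X_i$ by $v_B$ does not change the limit of the current. With (17), this shows that density and current approach $(\rho,j)$ as $h\to0$.

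**Step 4: removing the jumps.** At each interior time $t_J$, use (16) to choose
$$t^-\in[t_J-2h,t_J-h],\qquad t^+\in[t_J+h,t_J+2h]$$
with $E_n(X(t^\pm))\le C$. By (17), the empirical measures at $t^-$ and $t^+$ are within distance $Ch$.

Replace the motion on $[t^-,t^+]$ by the one from Lemma 5, and relabel the particles afterwards. This costs at most $Ch$. There are at most $T/(Mh)$ jumps. The action thus increases by at most $C/M$, and the density and current change by at most $C/M$ in total variation. A diagonal argument finishes the proof. ∎

**Proof of Theorem 1(a).** Only convexity remains. Take states $\zeta_1=(\rho_1,j_1)$ and $\zeta_2=(\rho_2,j_2)$ with distinct positive densities. Let $\bar\zeta=\theta\zeta_1+(1-\theta)\zeta_2$, with $0<\theta<1$.

Choose $a$ with $a(\rho_1-\rho_2)+(j_1-j_2)\cdot e_1=0$, where $e_1$ is the first coordinate vector. Let $\chi$ be smooth, $1$-periodic and $[0,1]$-valued, with mean $\theta$. Require it to equal $0$ or $1$ outside intervals of total length $\delta$ per period. For positive integers $l$, the fields
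$$\zeta^l=\lambda^{-1}\big[\zeta_2+(\zeta_1-\zeta_2)\chi(l(x_1+at))\big]$$
solve the continuity equation. They all have the same mass, which we may take as $m$, since $\mathcal L$ does not depend on $m$. They converge weakly to $\bar\zeta/\lambda$.

By (11), $\mathcal L$ is bounded on the segment $[\zeta_1,\zeta_2]$. The lower bound and Proposition 6 therefore give
$$T\mathcal L(\bar\zeta/\lambda)\le\mathcal A^+(\bar\zeta/\lambda)\le\liminf_l\mathcal A^+(\zeta^l)\le\frac T\lambda\big[\theta\mathcal L(\zeta_1)+(1-\theta)\mathcal L(\zeta_2)\big]+C\delta.$$
Let $\delta\to0$ and $\lambda\downarrow1$, and use lower semicontinuity.

If $\rho_1=\rho_2>0$, replace $\zeta_1$ by $\theta'\zeta_1$, use (10), and let $\theta'\uparrow1$. States of zero density are covered by (10) and (11). So $\mathcal L$ is convex. In particular it is continuous on $\{\rho>0\}$. ∎

**Proof of Theorem 1(c).** For smooth positive flows, take $g=\lambda^{-1}\mathcal L(\lambda\rho,\lambda j)$ in Proposition 6 and let $\lambda\downarrow1$. This gives $\mathcal A^+\le\mathcal A$.

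Extend a general flow across $0$ and $T$ by reflection in time, reversing the sign of $j$. By (11), $\mathcal L$ remains integrable. Convolve with an approximate identity that is compactly supported in time and strictly positive in space. Jensen's inequality and lower semicontinuity of $\mathcal A^+$ give $\mathcal A^+\le\mathcal A$ for all flows.

So there are $X^n\to(\rho,j)$ with $A_n(X^n)\to\mathcal A(\rho,j)$. Write $A_n(X^n;I)$ and $\mathcal A(I)$ for the actions on a time interval $I$. Applying (b) on $I$ and on its complement gives
$$A_n(X^n;I)\to\mathcal A(I).\tag{18}$$

Now let $x^n$ be admissible data for $\rho_0$, and fix $\sigma>0$. Choose $t_n\in[\sigma,2\sigma]$ with $\sigma E_n(X^n(t_n))\le CA_n(X^n;[0,2\sigma])$. By Cauchy–Schwarz,
$$\mathsf d^2(\mu_{x^n},\mu_{X^n(t_n)})\le C\sigma A_n(X^n;[0,2\sigma])+o(1).$$
Replace $X^n$ on $[0,t_n]$ by the motion from $x^n$ given by Lemma 5. Its action is at most $C\sigma+C\mathcal A([0,2\sigma])+o(1)$. Treat the final time in the same way, and let $\sigma\to0$ diagonally. ∎

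**Proof of Theorem 1(d).** The infima are bounded, by Lemma 5 for (3) and by the motion at rest for (4) and (5). For (3) and (4), the claims now follow from (b), (c) and the uniform convergence $\mu_{X^n(t)}\to\rho_t$.

For (5), write the discounted action as
$$\alpha^{-1}\int_0^\infty e^{-T/\alpha}A_n(X;[0,T])\,dT.$$
Compactness on bounded intervals, (b) and Fatou's lemma give the lower bound.

For the upper bound, take a flow of finite discounted action and apply (c) on $[0,T+1]$. Stop all particles at a time in $[T,T+1]$ where $E_n$ is at most its average over that interval. By (18), the discounted cost on $[0,T]$ converges. The remaining cost is asymptotically at most
$$Ce^{-T/\alpha}\big(1+\mathcal A([T,T+1])\big),$$
which tends to $0$ as $T\to\infty$. ∎

**Example.** In general $\mathcal L$ is not the sum of the one-particle effective Lagrangian and $e$.

Take $L=\frac12|v|^2+V(q)$, where $V\ge0$ vanishes exactly on $\mathbb Z^d$. Take $W$ soft and supported in $|q|\le\frac12$. The one-particle effective Lagrangian vanishes at $v=0$, and $e(\rho)=0$ for $\rho\le2^d$.

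Placing particles on lattice sites gives $\mathcal L(\rho,0)=0$ for $\rho\le1$. On the other hand, fix small balls around the sites. Each particle outside the balls costs at least $c$, and so does each additional particle in an occupied ball. Thus $\mathcal L(\rho,0)\ge c(\rho-1)$, and $\mathcal L$ has a corner at $\rho=1$.

## 5. Proof of Theorem 2

We return to $L=\frac12|v|^2$, without the added constant. Write $K(X)=\frac12\int n^{-d}\sum|\dot X_i|^2dt$.

**The effective Lagrangian.** Rigid translation of near-ground states gives $\mathcal L\le|j|^2/2\rho+e$.

Conversely, the mean kinetic energy of a convoy of velocity $v$ is at least $k|v|^2/2$. Its mean potential energy is at least that of some configuration in a cube of side $R$. So equality holds, and $e$ is convex by Theorem 1.

The same reasoning applies to $L=\frac\delta2|v|^2$. Apply Theorem 1(b) to this Lagrangian and let $\delta\to0$. For motions of bounded action converging to $(\rho,\rho u)$, we obtain
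$$\liminf\int U_n(X^n)\,dt\ge\iint e(\rho),\qquad\liminf K(X^n)\ge\frac12\iint\rho|u|^2.\tag{19}$$
The second inequality follows from the compactness argument in Section 3. Both hold on every time interval.

**Differentiability of $e$.** By (N) and Taylor's formula, if $|y|\le C_0|q|$ and $|\theta|$ is small, then
$$|W(q+\theta y)-W(q)-\theta\nabla W(q)\cdot y|\le C\theta^2w(|q|).\tag{20}$$

Fix $\rho>0$ and put $\phi(\lambda)=\lambda^de(\rho/\lambda^d)$. Configurations realizing $e(\rho)$ have $E\le CR^d$ by Lemma 4. Dilating them by $1\pm\theta$ and using (20) gives
$$\phi(1+\theta)+\phi(1-\theta)\le2\phi(1)+C\theta^2.$$
In terms of one-sided derivatives, this says $e'_+(\rho)\le e'_-(\rho)$. Since $e$ is convex, it follows that $e\in C^1(0,\infty)$. Convexity and the growth bounds also give $|p(\rho)|\le C(\rho+\rho^\gamma)$.

**Newton's equations.** Minimizers exist by the direct method.

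For singular $W$, let $r(t)$ be the distance between two particles. Finite action and Cauchy–Schwarz give $\int|\dot r|\,r^{-s/2}dt<\infty$. Since $s\ge2$, there are no collisions.

Minimizers thus solve the Euler–Lagrange equations $n^{-d}\ddot X_i=\nabla_{x_i}U_n(X)$, which are (6).

**Parts (b) and (c).** By Theorem 1(d), $A_n(X^n)\to\mathcal A(\rho,j)$. So both inequalities in (19) are equalities, with limits, on every time interval.

Expanding the square proves (b). Approximating $u$ by continuous fields in $L^2(\rho)$ then gives the weak convergence
$$n^{-d}\sum_i\dot X^n_i\otimes\dot X^n_i\,\delta_{X^n_i}\,dt\to\rho\,u\otimes u.\tag{21}$$

The microscopic energy is constant in time. Its integral over any interval $I$ converges to $\int_I\int(\frac12\rho|u|^2-e(\rho))$. This proves (c).

**Part (a).** We use the classical principle that convergence of energies forces convergence of the virial. See [MS] for a one-dimensional instance.

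Let $\xi\in C^\infty_c((0,T)\times\mathbb T;\mathbb R^d)$ and $\Psi_\theta(t,x)=x+\theta\xi(t,x)$. Let $\mathsf J_\theta=\det(I+\theta\nabla\xi)$, and put
$$V_n=\int n^{-d}\sum_i\ddot X^n_i\cdot\xi(t,X^n_i)\,dt.$$
By Newton's equations, (20), and the bound on $\int E_n\,dt$,
$$\int U_n(\Psi_\theta X^n)\,dt\le\int U_n(X^n)\,dt+\theta V_n+C\theta^2.$$

The deformed motions have bounded action, and their limiting density is $(\Psi_\theta)_\#\rho$. Apply (19) to them, and use $\int U_n(X^n)\,dt\to\iint e(\rho)$. This gives
$$\liminf_n\theta V_n\ge\iint\big[\mathsf J_\theta\,e(\rho/\mathsf J_\theta)-e(\rho)\big]-C\theta^2.$$

The derivative of $\mathsf Je(\rho/\mathsf J)$ in $\mathsf J$ is $p(\rho/\mathsf J)$. Letting $\theta\to0$ from both sides, with dominated convergence, gives
$$V_n\to\iint p(\rho)\operatorname{div}\xi.$$
This is the convergence of the force density. Integrating $V_n$ by parts in time and using (21) yields (7).

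Finally, $\mathcal A$ is convex. If $e$ is strictly convex, two minimizers with the same endpoints have the same $\rho$, and then the same $j$. So the whole sequence converges. ∎

## 6. Proof of Theorem 3

Lemma 5 permutes the particles. We now need a rearrangement that respects labels.

We use a theorem of Alon, Chung and Graham [ACG]. Consider a box in $\mathbb Z^d$ with at most $k$ sites per side. Every permutation of its sites can be carried out in at most $(2d-1)k$ rounds, where each round exchanges disjoint pairs of neighbouring sites.

**Lemma 7 (labelled rearrangement).** Let $d\ge2$ and $r,C_0>0$. There is $C=C(d,r,C_0)$ such that the following holds for small $h$ and $n\ge n_0(h)$.

Suppose $x,y\in(\mathbb R^d)^N$ project to $(r/n)$-separated configurations on $\mathbb T$, and $|x_i-y_i|\le C_0h$ for all $i$. Then there is a motion of duration $h$ taking each $x_i$ to $y_i$, with speeds at most $C$ and separation at least $1/(Cn)$.

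*Proof.* Take a grid of spacing $a=1/(M_0n)$, where $M_0\ge10\sqrt d/r$ is an even integer. Choose sites $x_i'$ and $y_i'$ within $\sqrt d\,a$ of $x_i$ and $y_i$. Require $x_i'$ to have even first coordinate and $y_i'$ to have odd first coordinate. These $2N$ sites are distinct on the torus.

Use the first and last thirds of the time for the straight motions $x_i\to x_i'$ and $y_i'\to y_i$. They keep separation at least $r/(2n)$. It remains to carry out the disjoint transpositions $(x_i'\ y_i')$.

Divide the circle into equal arcs of length between $10C_0h$ and $20C_0h$. Take a second division shifted by half an arc. Their products give $2^d$ partitions of $\mathbb T$ into cubes. Each segment $[x_i',y_i']$ lies inside a cube of some partition, and we assign the transposition to one such partition.

Treat the partitions in turn. In all cubes of a partition simultaneously, carry out the assigned transpositions by [ACG]. This takes at most $Ch/a$ rounds in total.

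To exchange neighbouring sites, move their occupants as antipodal points along half an ellipse. Its major axis is the edge, and its minor semi-axis is $a/4$. This is where $d\ge2$ is used. Disjoint edges are at distance at least $a$, so all particles stay at least $a/2$ apart.

Each round may last a time $a/C$, so speeds are bounded. Each particle stays within $Ch$ of its starting point, so it arrives at the correct lift. ∎

A $1/(Cn)$-separated configuration has bounded $E_n$. So the motion in Lemma 7 has action $O(h)$.

**The labelled upper bound.** We claim that, for fixed $\Lambda$,
$$\limsup_nA^\Lambda_n(X^n)\le\iint\Big(\frac12\bar\rho|\bar u|^2+\Lambda e(\bar\rho)\Big).\tag{22}$$
Fix $\lambda>1$ and then a small $\delta>0$. Repeat the construction of Proposition 6 with three changes.

1. Choose in advance finitely many configurations of distinct points, in cubes of side at least $1/\delta$. For each $r$ in the range of $\lambda\bar\rho$, one of them should have density within $\delta$ of $r$ and energy per volume at most $e(r)+\delta$. This is possible by compactness and continuity of $e$. Use them in place of the convoys, translating rigidly with velocity $\bar u_B$. For large $n$ the resulting configurations are $(r_0/n)$-separated, with $r_0$ independent of $h$ and $M$.

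2. Give the block of $B=J\times Q$ exactly those labels $i$ with $Y_i(t_J)\in Q$. Their number satisfies $N_B/n^d\to\int_Q\bar\rho_{t_J}$. As in Step 3 of Proposition 6, particle $i$ then stays within $Ch$ of $Y_i$.

3. Remove the jumps with Lemma 7, on time windows of length $h$. Attach the endpoints $Y(0)$ and $Y(T)$ in the same way. Both are separated at scale $1/n$, since the flow of $\bar u$ is bi-Lipschitz.

The computation in Step 2 of Proposition 6 bounds the action, as $n\to\infty$ and $h\to0$, by
$$\iint\Big(\frac12\bar\rho|\bar u|^2+\frac\Lambda\lambda e(\lambda\bar\rho)\Big)+C_\lambda(\delta+\delta^{\kappa-d})+\frac{C_{\lambda,\delta}}M.$$
Let $M\to\infty$, then $\delta\to0$, then $\lambda\downarrow1$. This proves (22).

**Comparison with the smooth flow.** We adapt Brenier's short-time minimality argument [Br]. Put $\xi_i=X^n_i-Y_i$, which vanishes at $0$ and $T$. Since $\ddot Y_i=-\nabla\psi(t,Y_i)$,
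$$\int\tfrac12\big(|\dot X^n_i|^2-|\dot Y_i|^2\big)dt=\int\big(\tfrac12|\dot\xi_i|^2+\nabla\psi(t,Y_i)\cdot\xi_i\big)dt.$$
The Hessian bound gives
$$\nabla\psi(t,Y_i)\cdot\xi_i\ge\psi(t,X^n_i)-\psi(t,Y_i)-\tfrac{b_0}2|\xi_i|^2.$$
Put $c_0=\frac12(1-b_0T^2/\pi^2)>0$. Wirtinger's inequality yields
$$c_0\int n^{-d}\sum_i|\dot\xi_i|^2dt\le K(X^n)-K(Y)-\int n^{-d}\sum_i\big(\psi(t,X^n_i)-\psi(t,Y_i)\big)dt.$$

Take a subsequence that realizes $D(\Lambda)$ and along which $X^n$ converges to a flow $(\rho,j)$. We have $K(Y)\to\frac12\iint\bar\rho|\bar u|^2$. By (22) and (19),
$$c_0D(\Lambda)\le-\iint\big[\Lambda\big(e(\rho)-e(\bar\rho)\big)+\psi\,(\rho-\bar\rho)\big].\tag{23}$$

In case (a), $\Lambda=1$ and $\psi=-e'(\bar\rho)$. The integrand is nonnegative by convexity, so $D(1)=0$.

In case (b), put $\tilde e(r)=e(r)-e(m)-e'(m)(r-m)$. Since $\int(\rho-m)\,dx=0$, (23) gives
$$c_0D(\Lambda)\le T\sup_{r\ge0}\big[\|\psi\|_\infty|r-m|-\Lambda\tilde e(r)\big].$$
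The function $\tilde e$ is convex and vanishes only at $m$. So for each $\delta>0$ there is $c_\delta>0$ with $\tilde e(r)\ge c_\delta|r-m|$ whenever $|r-m|\ge\delta$. Hence the supremum tends to $0$ as $\Lambda\to\infty$.

For $W=|q|^{-s}$ we have $\tilde e(r)\ge c(r-m)^2$, and the supremum is at most $C/\Lambda$. ∎

**Remark (labels can create heat).** Theorem 2(b) depends on the particles being indistinguishable.

Let $d\ge2$, $m=1$ and $n$ even. Start from the lattice $n^{-1}\mathbb Z^d$, and prescribe the endpoints of $Y_i=x_i\pm te_1$, with the sign alternating from row to row in the second coordinate. Use blocks that move with velocity $\pm e_1$ in alternate lanes of width $h$, and apply Lemma 7 at both ends. The construction above gives $\limsup\min A_n\le T(\frac12+e(1))$.

Every competitor satisfies
$$K(X)=\frac T2+\frac12\int n^{-d}\sum_i|\dot X_i-\dot Y_i|^2dt.$$
By (19) and Jensen's inequality, the last term tends to $0$ for minimizers. The limit therefore has zero bulk velocity, but kinetic energy $\frac12$ per particle.
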